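\documentclass[paper=A4]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\uv}{\mathbf{e}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{On the absence of alternating sums in massless propagators up to four loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
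\maketitle

\begin{abstract}
We prove that every coefficient in the $\varepsilon$-expansion of a massless propagator with at most four loops is a rational linear combination of multiple zeta values. This holds for planar and non-planar graphs, with arbitrary insertions, numerators and subdivergences. It excludes the alternating Euler sums that earlier all-order results had to admit.

The proof extends to an infinite family of graphs. This family contains all graphs of vertex-width three, non-planar graphs with arbitrarily many loops, and all five-loop propagators with a triangle.
\end{abstract}

\section{Introduction and results}

A massless propagator, or $p$-integral, belongs to a graph $G'$ with $h$ loops and two external legs. For a Euclidean external momentum of unit length it reads
\begin{equation}
\Phi_{G'}=\prod_{i=1}^h\int\frac{\dd^D \ell_i}{\pi^{D/2}}\ \prod_{e}\frac{1}{(k_e^2)^{a_e}},
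\end{equation}
where $k_e$ is the momentum of the edge $e$. This function is meromorphic in $D$ and the indices $a_e$. Its \emph{$\varepsilon$-expansion} is the Laurent series along a line
\begin{equation}\label{eq:line}
D=D_0-2\varepsilon,\quad a_e=n_e+\varepsilon\nu_e
\qquad (D_0\in2\mathbb{N},\ n_e\in\Z,\ \nu_e\in\Q)
\end{equation}
that is not contained in the polar locus. We ask whether the coefficients lie in the $\Q$-algebra $\MZ$ spanned by $1$ and the multiple zeta values (MZV)
\begin{equation}
\zeta_{m_1,\ldots,m_r}=\sum_{0<k_1<\cdots<k_r}k_1^{-m_1}\cdots k_r^{-m_r},\qquad m_r\geq2.
\end{equation}

Bierenbaum and Weinzierl \cite{BW} proved this at two loops. Brown \cite{Brown1,Brown2} introduced linear reducibility and proved it whenever the vacuum graph $G$, obtained by glueing the legs of $G'$ into one edge, has vertex-width at most three. All such graphs are planar.

Panzer \cite{Panzer1} showed that all propagators up to four loops are linearly reducible, and he included subdivergences in \cite{Panzer2,Thesis}. For the cuts of $K_{3,3}$, of the cube and of four non-planar graphs with five loops, however, this confines the coefficients only to alternating Euler sums. He observed that these sums combined into MZV in every coefficient he computed, and left the explanation open.

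The same observation was made for the four-loop master integrals with $\nu_e=0$: algebraically to weight seven \cite{BC}, and by numerical fits to weight twelve \cite{LSS} and recently sixteen \cite{VKKL}. To our knowledge it has not been proved to all orders, even for the non-planar three-loop propagator.

\paragraph{Three and four loops:}
Let $\gamma_E$ denote Euler's constant. Our main result is

\begin{theorem}\label{thm:main}
For every massless propagator $G'$ with $h\leq4$ loops, with or without subdivergences, all coefficients of the $\varepsilon$-expansion of $e^{h\gamma_E\varepsilon}\Phi_{G'}$ lie in $\MZ$.
\end{theorem}

The normalization $G_0^{-h}$ of \cite{Panzer1} differs from $e^{h\gamma_E\varepsilon}$ by a unit of $\MZ[[\varepsilon]]$, so it may be used as well. Numerators are covered in section~\ref{sec:tensor}.

\paragraph{Arbitrary loop order:}
The \emph{boundary} of a set of edges consists of the vertices that meet both this set and its complement.

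\begin{definition}\label{def:F}
A graph belongs to the class $\cF$ if its edges can be ordered as $e_1,\ldots,e_N$ such that, for some $0\leq m\leq N$,
\begin{enumerate}
\item the boundary of $\{e_1,\ldots,e_i\}$ has at most three vertices for every $i\geq m$, and
\item the \emph{core} $\{e_1,\ldots,e_m\}$ has at most five loops after all its boundary vertices are identified.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:family}
The conclusion of theorem~\ref{thm:main} holds for every propagator whose glued graph lies in $\cF$. In particular it holds for all five-loop propagators whose glued graph contains a triangle.
\end{theorem}

The case $m=0$ is Brown's theorem on vertex-width three, and $m=N$ is theorem~\ref{thm:main}.

We use neither linear reducibility nor computer calculations. We keep one ratio $t$ of Schwinger parameters fixed and show that a single class in a Grothendieck group controls both the singularities in $t$ and the monodromy of the remaining integral. Section~\ref{sec:parametric} sets up the notation and section~\ref{sec:criterion} proves this criterion. We verify it at three and four loops in sections~\ref{sec:three} and~\ref{sec:four}, and for $\cF$ in section~\ref{sec:more}. Section~\ref{sec:comments} contains comments and the relation to earlier methods.

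\section{Parametric representation}\label{sec:parametric}

Put $d=D/2$. For a subgraph $\gamma$ with $h_\gamma$ loops let $\omega_\gamma=\sum_{e\in\gamma}a_e-d\,h_\gamma$. To a vacuum graph $G$ with edge set $E$ we assign the projective integral
\begin{equation}
I_G(a,d)=\int\Omega\ \psi_G^{-d}\prod_{e\in E}\alpha_e^{a_e-1},
\qquad
\psi_G=\sum_{T}\prod_{e\notin T}\alpha_e,
\end{equation}
as a function on the hyperplane $\omega_G=0$. The sum runs over spanning trees, and we evaluate the integral by setting one $\alpha_e=1$. If $G$ is the glued graph of $G'$, and the index of the new edge is fixed by $\omega_G=0$, then \cite{Panzer1}
\begin{equation}\label{eq:glue}
\Phi_{G'}=\frac{\Gamma(d)}{\prod_{e\in E}\Gamma(a_e)}\,I_G .
\end{equation}
We may assume that $G$ is \emph{biconnected} (any two edges lie on a common cycle), because $\Phi_{G'}$ is scaleless otherwise. Graphs with a single edge count as biconnected and have $I_G=1$.

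\begin{definition}
A meromorphic function on a rational affine subspace of $(a,d)$-space is of \emph{zeta type} if near every integer point it equals a power series with coefficients in $\MZ$, divided by a product of rational linear forms.
\end{definition}

A number lies in $\MZ$ if and only if it is annihilated by all $\Q$-linear maps $\lambda\colon\C\to\Q$ that vanish on $\MZ$. We apply such maps to series coefficientwise. This shows, for example, that a power series over $\MZ$ that is divisible by a rational linear form has its quotient over $\MZ$ too.

Recall that $\ln\Gamma(1-z)=\gamma_Ez+\sum_{n\geq2}\zeta_nz^n/n$. Hence a ratio of products of $\Gamma$-functions with integral linear arguments is of zeta type, provided the arguments in the numerator and in the denominator have the same sum. This applies to $\Gamma(d)^{h+1}/\prod_{e\in E}\Gamma(a_e)$. So if $I_G$ is of zeta type, then so is $\Gamma(d)^h\Phi_{G'}$ by \eqref{eq:glue}. After cancelling common linear factors we may restrict it to the line \eqref{eq:line}. Theorems~\ref{thm:main} and~\ref{thm:family} therefore follow once we know that $I_G$ is of zeta type.

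\subsection{Poles and subdivergences}

Let $G$ be biconnected with at least two edges. Let $\mathcal{D}$ be the set of non-empty proper subgraphs $\gamma$ for which both $\gamma$ and $G/\gamma$ are biconnected. We use two standard facts \cite{Speer,Hepp}. First, $I_G$ converges on the non-empty open cone where $\operatorname{Re}\omega_\gamma>0$ for all $\gamma\in\mathcal{D}$, and these inequalities define its distinct facets. Second,
\begin{equation}\label{eq:residue}
\operatorname*{Res}_{\omega_\gamma=0}I_G=I_\gamma\,I_{G/\gamma}\qquad(\gamma\in\mathcal{D}),
\end{equation}
because $\psi_\gamma\psi_{G/\gamma}$ is the part of $\psi_G$ of lowest degree in the variables of $\gamma$. The next lemma is a form of the analytic regularization of \cite{Panzer2,Thesis}.

\begin{lemma}\label{lem:poles}
$I_G$ is meromorphic, with at most simple poles on the hyperplanes $\omega_\gamma=-n$ for $\gamma\in\mathcal{D}$ and integers $n\geq0$. Moreover:
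\begin{enumerate}
\item If its Taylor coefficients at all integer points of convergence lie in $\MZ$, then $I_G$ is of zeta type.
\item If $I_\gamma$ and $I_{G/\gamma}$ are of zeta type, then so is the residue on each hyperplane $\omega_\gamma=-n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Integration by parts with $\sum_{e\in\gamma}\alpha_e\partial_{\alpha_e}$ gives
\begin{equation}\label{eq:ibp}
\omega_\gamma\,I_G(a,d)=d\sum_T\big(|\gamma\setminus T|-h_\gamma\big)\,I_G(a+1_{E\setminus T},d+1).
\end{equation}
The shift raises every $\omega_{\gamma'}$ by $|\gamma'\setminus T|-h_{\gamma'}\geq0$, and in each non-zero term it raises $\omega_\gamma$ by at least one. By iteration we move any given point into the domain of convergence, and each denominator $\omega_\gamma+n$ occurs at most once per term. This proves the description of the poles and claim 1. For $n>0$, \eqref{eq:ibp} expresses the residue at $\omega_\gamma=-n$ through shifted residues with smaller $n$. So claim 2 follows from \eqref{eq:residue}.
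\end{proof}

\subsection{Euler characteristics with monodromy}

For a complex variety $B$ let $K(B)$ be the Grothendieck ring of constructible sheaves of $\C$-vector spaces. A condition in square brackets denotes the constant sheaf on the set where the condition holds, extended by zero. We write the direct image with compact supports, $\sum_j(-1)^jR^j\pi_!$, as a \emph{sum} over the fibres of $\pi$.

Over a point, such a sum is an Euler characteristic in $K(\mathrm{pt})=\Z$. Over a general base it also records the composition factors of the monodromy. Sums are additive, can be iterated in any order and can be evaluated separately on the strata of the base.

An affine space contributes $1$, the group $\C^*$ contributes $0$, and a bundle of Grassmannians $\mathrm{Gr}(j,r)$ contributes $\binom rj$. For regular functions $A$ and $B$ on the base we therefore have
\begin{equation}\label{eq:rules}
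\sum_{s\in\C}[As+B\neq0]=[A=0][B\neq0],
\qquad
\sum_{s\in\C^*}[As+B\neq0]=-[AB\neq0].
\end{equation}
We also use the \emph{scaling rule}: a family on whose fibres $\C^*$ acts without fixed points has sum zero, since it can be cut into $\C^*$-bundles.

\section{A criterion for multiple zeta values}\label{sec:criterion}

Let $G$ be biconnected, with edges $1,\ldots,n+2$ and $n\geq1$. Set $\alpha_1=t$ and $\alpha_2=1$.

\begin{definition}
The pair of edges $1,2$ is \emph{admissible} if there is a non-zero polynomial $\vartheta$ in the Schwinger parameters, with non-negative coefficients, such that
\begin{equation}\label{eq:admissible}
\sum_{(\alpha_3,\ldots,\alpha_{n+2})\in(\C^*)^n}[\vartheta\psi_G\neq0]\ \in\ \Z+\Z\,[t=-1]\ \subset K(\C^*).
\end{equation}
\end{definition}

We take $\vartheta=1$ until section~\ref{sec:more}.

Let $\cA$ be the span, over $\Q[t,t^{-1},(1+t)^{-1}]$, of the hyperlogarithms $L_w(t)$ with letters $\dd t/t$ and $\dd t/(1+t)$, regularized at $t=0$. Expansion at zero embeds $\cA$ into $\Q((t))[\ln t]$. The algebra $\cA$ is closed under primitives, and regularized limits at $\infty$ lie in $\MZ$ \cite{Brown1}. So every convergent integral over $(0,\infty)$ of an element of $\MZ\otimes\cA$ lies in $\MZ$.

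Fix an integer point $(a,d)$ where $I_G$ converges. For $F=\psi_G^{\nu_0}\prod_{e\neq2}\alpha_e^{\nu_e}$ with integer exponents define
\begin{equation}
J(t,\varepsilon)=\int_{\R_+^n}F^\varepsilon\eta=\sum_{k\geq0}J_k(t)\,\varepsilon^k,
\qquad
\eta=t^{a_1}\psi_G^{-d}\prod_{e\geq3}\alpha_e^{a_e-1}\dd\alpha_e .
\end{equation}
For small $\varepsilon$ this converges for some $t>0$ by Fubini's theorem. As $\psi_G$ has positive coefficients, it then converges and is holomorphic near the whole positive axis.

\begin{proposition}\label{prop:hyperlog}
If the pair $1,2$ is admissible, then $J_k\in\C\otimes\cA$ for all $k$.
\end{proposition}
\begin{proof}
We prove this with an additional factor $\vartheta^{\nu'}$ in $F$. Since $J_k$ is a polynomial in the exponents, we may exclude finitely many hyperplanes of them.

Let $X=\{\vartheta\psi_G\neq0\}\subset\C^*\times(\C^*)^n$, with fibres $X_t$. Choose a finite set $\Sigma\ni-1$ such that $X$ is a topological fibre bundle over $B=\C^*\setminus\Sigma$ \cite{Verdier}, and a base point $t_*>0$ in $B$. Let $\Lambda=\C[z,z^{-1}]$, and let $\cL$ be the pull-back under $F$ of the rank one local system of $\Lambda$-modules on $\C^*$ with monodromy $z$. Its specialization $\cL_\varepsilon$ at $z=e^{2\pi i\varepsilon}$ is spanned by the branches of $F^\varepsilon$.

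\emph{Step 1: Generic vanishing.}
For each $t\in\Sigma\cup\{t_*\}$ choose a normal crossing compactification of $X_t$. The functions $\alpha_e,\psi_G,\vartheta$ embed $X_t$ as a closed subvariety of a torus. So along each boundary divisor, one of them has non-zero order. For exponents outside finitely many hyperplanes, $F$ thus has non-zero order along all these divisors.

For small $\varepsilon\neq0$ all local monodromies of $\cL_\varepsilon$ are then non-trivial, so ordinary and locally finite homology agree. As $X_t$ is smooth and affine, $H_j(X_t,\cL_\varepsilon)=0$ for $j\neq n$. By Poincar\'e duality the intersection pairing of $H_n(X_t,\cL_\varepsilon)$ with $H_n(X_t,\cL_{-\varepsilon})$ is perfect. By \eqref{eq:admissible}, the dimension $r=(-1)^n\chi(X_t)$ of these spaces is the same for all $t\neq0,-1$.

\emph{Step 2: A compact cycle.}
Choose a smooth projective toric compactification of $(\C^*)^n$ whose fan refines the normal fan of the Newton polytope of $\vartheta\psi_G$ at $t=t_*$. In each chart, $\vartheta$ and $\psi_G$ are monomials times polynomials with non-negative coefficients and non-zero constant term. Hence the closure of $\R_+^n$ is a manifold with corners that avoids the closure of $\{\vartheta\psi_G=0\}$.

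We may assume that $F$ also has non-zero order along every toric divisor. The usual regularization \cite[section 3.2]{AK} replaces the intervals normal to the boundary by small circles. It yields a compact cycle $C$ with coefficients in $\cL$ and a non-zero $R\in\Lambda$ such that
\begin{equation}\label{eq:compact}
R(e^{2\pi i\varepsilon})\,J(t,\varepsilon)=\int_CF^\varepsilon\eta
\end{equation}
for $t$ near $t_*$. Transport of $C$ continues $J$ along every path in $B$, for $\varepsilon$ in a fixed punctured disc.

\emph{Step 3: No singularity at $t_0\in\Sigma\setminus\{-1\}$.}
Fix a small $\varepsilon\neq0$ and compact cycles representing bases of $H_n(X_{t_0},\cL_{\pm\varepsilon})$. For $t$ close to $t_0$, a neighbourhood of their supports in $(\C^*)^n$ lies in $X_t$. So they are cycles in $X_t$ as well, with the same invertible $r\times r$ intersection matrix. They therefore form bases of $H_n(X_t,\cL_{\pm\varepsilon})$.

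Near $t_0$, every branch of $J(\cdot,\varepsilon)$ is thus a constant linear combination of integrals over fixed compact cycles, and is holomorphic at $t_0$. By Cauchy's formula in $\varepsilon$, the same holds for every branch of $J_k$.

\emph{Step 4: Unipotence.}
The group $\pi=\pi_1(B,t_*)$ acts on the finitely generated $\Lambda$-modules $H_j=H_j(X_{t_*},\cL)$. By step 1 they are torsion for $j\neq n$, and the quotient $M$ of $H_n$ by its torsion is free of rank $r$. Universal coefficients give $\pi$-equivariant exact sequences
\[
0\to\operatorname{coker}(z-1\,|\,H_j)\to H_j(X_{t_*},\C)\to\ker(z-1\,|\,H_{j-1})\to0 .
\]
A finitely generated torsion module has finite dimension, so kernel and cokernel of $z-1$ on it have the same composition factors. In the Grothendieck group of representations of $\pi$ this leaves
\begin{equation}
(-1)^n\big[M/(z-1)M\big]=\sum_j(-1)^j\big[H_j(X_{t_*},\C)\big]=\sum_j(-1)^j\big[H_c^j(X_{t_*},\C)\big].
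\end{equation}
By \eqref{eq:admissible} the right side is a multiple of the trivial representation. So all composition factors of $M/(z-1)M$ are trivial, and the augmentation ideal $\mathfrak{a}\subset\C[\pi]$ satisfies $\mathfrak{a}^{rm}M\subset(z-1)^mM$ for all $m$. Torsion classes have vanishing integrals. Hence \eqref{eq:compact} shows that each $J_k$ is annihilated by a power of $\mathfrak{a}$.

\emph{Step 5: Conclusion.}
By \eqref{eq:compact}, $J_k$ is a period of the family $X$ with coefficients in the regular connection $\dd+\varepsilon\,\dd F/F$, taken modulo a power of $\varepsilon$. The Gauss--Manin connection is then regular \cite[II.7.9]{Deligne}, so $J_k$ has moderate growth at $0$, $-1$ and $\infty$.

Suppose that a multivalued function of moderate growth on $\C\setminus\{0,-1\}$ is annihilated by $\mathfrak{a}^{m+1}$. Its $m$-fold variations around $0$ and $-1$ are single-valued, so they lie in $\C[t,t^{-1},(1+t)^{-1}]$. The $m$-fold variations of the $L_w$ of weight $m$ form a constant invertible matrix. After subtracting an element of $\C\otimes\cA$, the function is therefore annihilated by $\mathfrak{a}^m$. Induction on $m$ finishes the proof.
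\end{proof}

The constants in $J_k$ are determined by smaller graphs.

\begin{theorem}\label{thm:criterion}
If $G$ has an admissible pair of edges, and all its proper biconnected minors have integrals of zeta type, then $I_G$ is of zeta type.
\end{theorem}
\begin{proof}
By proposition~\ref{prop:hyperlog} we can expand $J_k=\sum_{j,l}c_{j,l}\,t^j\ln^lt$ at zero. The Mellin transform $\int_0^\infty t^{s-1}J_k\,\dd t$ converges for small $s$ and continues to the left. At $s=-j$ its polar part is
\begin{equation}\label{eq:polar}
\sum_l\frac{(-1)^l\,l!\,c_{j,l}}{(s+j)^{l+1}}.
\end{equation}
On the other hand, this transform is the coefficient of $\varepsilon^k$ in $I_G$, evaluated with $(a_1,a_2)$ shifted by $(s,-s)$ and displaced by $\varepsilon$ times an integer vector.

Near the integer point that corresponds to $s=-j$ and $\varepsilon=0$, lemma~\ref{lem:poles} gives $I_G=f/\prod_i\ell_i$ with $f$ holomorphic and pairwise non-proportional rational linear forms $\ell_i$. Each $\ell_i$ depends on $s$, because all $\omega_\gamma$ with $\gamma\in\mathcal{D}$ are positive at $s=\varepsilon=0$.

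Let $\lambda\colon\C\to\Q$ be linear and zero on $\MZ$. All residues are of zeta type, so the formal series $\lambda(f)$ vanishes on every hyperplane $\ell_i=0$. It is thus divisible by $\prod_i\ell_i$. If we expand $f/\prod_i\ell_i$ first in $\varepsilon$ and then in $s+j$, it follows that $\lambda$ annihilates the coefficients of all negative powers of $s+j$. By \eqref{eq:polar} this means $\lambda(c_{j,l})=0$.

So $(\lambda\otimes\mathrm{id})J_k\in\cA$ has vanishing expansion and is zero. As $\lambda$ was arbitrary, $J_k\in\MZ\otimes\cA$ and $\int_0^\infty J_k\,\dd t/t\in\MZ$. This is the $k$-th Taylor coefficient of $I_G$ at $(a,d)$ in an arbitrary integer direction. By interpolation all Taylor coefficients lie in $\MZ$, and lemma~\ref{lem:poles} applies.
\end{proof}

\begin{corollary}\label{cor:induction}
Suppose that every simple $3$-connected graph in a minor-closed class has an admissible pair. Then $I_G$ is of zeta type for all biconnected $G$ in this class.
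\end{corollary}
\begin{proof}
We use induction on the number of edges. With two or three edges, $G$ is a cycle or a set of parallel edges. Then $I_G$ equals $\prod_e\Gamma(a_e)/\Gamma(d)$ or $\prod_e\Gamma(d-a_e)/\Gamma(d)$, which are of zeta type.

A larger graph that is not simple and $3$-connected splits at two vertices into parts $\gamma_1,\gamma_2$ with at least two edges each. Closing $\gamma_i$ with one edge gives a proper biconnected minor $G_i$. Integrating out the one-scale subgraph $\gamma_1$ in \eqref{eq:glue} yields
\[
I_G=\frac{\Gamma(d)}{\Gamma(\omega_{\gamma_1})\,\Gamma(d-\omega_{\gamma_1})}\,I_{G_1}I_{G_2},
\]
which is of zeta type. All other graphs are covered by theorem~\ref{thm:criterion}.
\end{proof}

\section{Propagators with three loops}\label{sec:three}

We will show that two edges at a trivalent vertex form an admissible pair. To this end we first keep all three parameters at that vertex fixed.

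\subsection{Three-terminal networks}

A \emph{network} is a graph $H$ with three labelled \emph{terminals}, not necessarily distinct, such that each component contains a terminal. The other vertices are \emph{internal}. Let $H^Y$ be obtained by joining a new vertex to the terminals, through edges with parameters $x_1,x_2,x_3$. Let $H^\Delta$ be obtained by adding a triangle on the terminals, with parameter $1/y_k$ opposite to terminal $k$. Sorting spanning trees by the new edges they contain gives
\begin{equation}\label{eq:YD}
\psi_{H^Y}=\varphi+g\cdot x+\psi\,q(x),
\qquad
y_1y_2y_3\,\psi_{H^\Delta}=\psi+g\cdot y+\varphi\,q(y).
\end{equation}
Here $q(x)=x_1x_2+x_2x_3+x_3x_1$, while $\psi$, $g=(g_1,g_2,g_3)$ and $\varphi$ are homogeneous polynomials of consecutive degrees in the parameters $\alpha$ of $H$. Define
\begin{equation}
\rho_H(x)=\sum_{\alpha\in(\C^*)^{E_H}}[\varphi+g\cdot x+\psi q(x)\neq0],
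\qquad
\sigma_H(y)=\sum_{\alpha\in(\C^*)^{E_H}}[\psi+g\cdot y+\varphi q(y)\neq0].
\end{equation}
Rescaling $\alpha$ shows that, away from the origin, both are pulled back from $\PP^2$. The star-triangle substitution $x=y/q(y)$ makes the two polynomials proportional. Hence $\rho_H=\sigma_H$ off the conic $q=0$.

Let $\uv_1,\uv_2,\uv_3$ be the unit vectors. Let $\cS\subset K(\PP^2)$ be the $\Z$-span of the constant sheaves on
\begin{itemize}
\item the plane $\PP^2$ and the conic $q=0$,
\item the six lines $x_i=0$ and $x_i+x_j=0$,
\item the six points $\uv_i$ and $\uv_i-\uv_j$.
\end{itemize}
Put $(T_k\rho)(x)=\sum_{s\in\C^*}\rho(x+s\uv_k)$. The integer $\rho(0)$ affects only the value of $T_k\rho$ at the point $\uv_k$, so it will play no role.

\begin{lemma}\label{lem:S}
$\cS$ is stable under $T_1,T_2,T_3$ and under multiplication by $[q=0]$. For $\rho\in\cS$,
\begin{equation}\label{eq:last}
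\sum_{x_3\in\C^*}\rho(t,1,x_3)\in\Z+\Z\,[t=-1].
\end{equation}
\end{lemma}
\begin{proof}
The six lines meet the conic only in the points $\uv_i$, which gives the claim on multiplication.

For $T_3$ we may add the term $s=0$ and sum over $s\in\C$. Away from $\uv_3$, the generators then transform as follows. The plane, and each line not through $\uv_3$, gives $1$. The three lines $x_1=0$, $x_2=0$ and $x_1+x_2=0$ are reproduced. The conic gives $[x_1+x_2\neq0]$. Each point gives zero or one of these three lines.

Finally, \eqref{eq:last} equals $(T_3\rho)(t,1,0)$, and every generator restricts there to $0$, $1$ or $[t=-1]$.
\end{proof}

So $\rho_H\in\cS$ implies that $H^Y$ has an admissible pair. The next lemma treats the operations that generate vertex-width three, in the spirit of the recursion for forest functions in \cite{Thesis}. A \emph{leg} at terminal $k$ is a new edge attached there, whose free end becomes the terminal $k$.

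\begin{lemma}\label{lem:reduce}
\begin{enumerate}
\item If $H$ is disconnected or two terminals coincide, then $\rho_H,\sigma_H\in\cS$.
\item A self-loop or an internal vertex of degree one forces $\rho_H=\sigma_H=0$. Merging two parallel edges, or the two edges at an internal vertex of degree two, changes only the signs of $\rho_H$ and $\sigma_H$.
\item Let $H_0$ have distinct terminals and at least one edge. If $H$ arises by attaching a leg at terminal $k$, then $\rho_H=T_k\rho_{H_0}$. If $H$ arises by joining the other two terminals with an edge, then $\sigma_H=T_k\sigma_{H_0}$. In both cases, $\rho_{H_0},\sigma_{H_0}\in\cS$ implies $\rho_H,\sigma_H\in\cS$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. After relabelling we have $g_1=g_2$, $g_3=0$ and $\psi\varphi=0$. Both polynomials in \eqref{eq:YD} take the form $A\,(x_1+x_2)+B\,b$ with $b\in\{1,q\}$, where the degrees of $A$ and $B$ in $\alpha$ differ by one. Summing first over the common scale of $\alpha$, we obtain from \eqref{eq:rules} an integer multiple of $[(x_1+x_2)b\neq0]\in\cS$. If $H$ has no edges, only one of the two terms is present and the claim is clear.

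2. In the first case, the condition does not depend on one of the variables. In the second it depends on two variables only through $s+s'$, where $s,s'\in\C^*$ are the parameters or their inverses. The fibres of $s+s'$ contribute $-1$ over $\C^*$ and $0$ over the origin.

3. A leg with parameter $s$ shifts $x_k$ by $s$, and an edge with parameter $1/s$ shifts $y_k$ by $s$. This gives the two formulas. The two cases differ only by $\psi\leftrightarrow\varphi$, so consider a leg at terminal $3$.

Off the conic, $\sigma_H=\rho_H$. On the conic, the condition for $\sigma_H$ reads $c\psi+g\cdot y\neq0$ in terms of the polynomials of $H_0$, with $c=1+s(y_1+y_2)$. Except at the point $\uv_3$, the number $c$ runs through $\C\setminus\{1\}$. The value $c=0$ contributes zero by the scaling rule. Any other value is absorbed by rescaling $\alpha$. Since $\chi(\C\setminus\{0,1\})=-1$, we get
\[
\sigma_H\in[q\neq0]\,\rho_H-[q=0]\,\sigma_{H_0}+\Z\,[y=\uv_3]\subset\cS.\qedhere
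\]
\end{proof}

We call $H$ \emph{irreducible} if none of these reductions applies. Then $H$ is connected and simple. Its terminals are distinct, pairwise non-adjacent and of degree at least two, and its internal vertices have degree at least three. With $v$ internal vertices we have $v\geq2$ and $2|E_H|\geq3v+6$. The loop number therefore satisfies
\begin{equation}\label{eq:count}
h_H=|E_H|-v-2\geq\tfrac{v}{2}+1 .
\end{equation}

Let $\bar\rho_H$ and $\bar\sigma_H$ be the sums over all $\alpha\in\C^{E_H}$. Setting parameters to zero contracts the corresponding edges, or kills the polynomials if these edges contain a cycle. Thus
\begin{equation}\label{eq:sectors}
\bar\rho_H=\sum_{\text{forests }S\subseteq E_H}\rho_{H/S},
\end{equation}
and likewise for $\sigma$. In an induction over the number of edges we may therefore use $\bar\rho_H,\bar\sigma_H$ in place of $\rho_H,\sigma_H$.

\subsection{The non-planar graph $K_{3,3}$}

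\begin{proposition}\label{prop:two}
If $H$ has at most two loops, then $\rho_H,\sigma_H\in\cS$.
\end{proposition}
\begin{proof}
By induction and lemma~\ref{lem:reduce} we may take $H$ irreducible. Then \eqref{eq:count} forces $H=K_{2,3}$, which consists of two stars with parameters $\beta,\beta'\in\C^3$, and $H^Y=K_{3,3}$. With $b(\beta,x)=q(\beta+x)-q(\beta)-q(x)$ we have
\[
\psi=q(\beta+\beta'),\qquad g\cdot x=b(\beta,x)q(\beta')+b(\beta',x)q(\beta),\qquad\varphi=q(\beta)q(\beta').
\]
Put $w=q(\beta)x+q(x)\beta$. Then
\[
\psi_{H^Y}=q(\beta+x)\,q(\beta')+b(\beta',w)+q(\beta)q(x)
\quad\text{and}\quad
q(w)=q(\beta)q(x)q(\beta+x).
\]
If $q(\beta+x)\neq0$, this polynomial is a multiple of $q\big(\beta'+w/q(\beta+x)\big)$. The sum over $\beta'$ then vanishes by the scaling rule. If $q(\beta+x)=0$, the sum is $[w=0][q(\beta)q(x)\neq0]$. These conditions are equivalent to $\beta=-x$ and $q(x)\neq0$. Hence $\bar\rho_H=[q\neq0]$.

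Off the conic, $\bar\sigma_H=\bar\rho_H$. The family defining $\bar\sigma_H$ is equivariant under $\mathrm{SO}(q)$, which acts transitively on the conic. As the conic is simply connected, $\bar\sigma_H$ is constant on it.
\end{proof}

A simple graph with all degrees at least four has $|E|\geq2|V|$ and $|V|\geq5$, hence at least six loops. So a simple $3$-connected graph $G$ with $h_G\leq5$ has a trivalent vertex, and $G=H^Y$ for a network $H$ with $h_G-2$ loops. For $h_G\leq4$, proposition~\ref{prop:two}, lemma~\ref{lem:S} and corollary~\ref{cor:induction} now prove theorem~\ref{thm:main} up to three loops.

\section{Propagators with four loops}\label{sec:four}

By the same argument, theorem~\ref{thm:main} follows in full from

\begin{proposition}\label{prop:three}
If $H$ has at most three loops, then $\rho_H\in\cS$.
\end{proposition}

We again use induction on the number of edges. Removing a leg requires only $\rho_{H_0}\in\cS$. Removing an edge between terminals leaves a network that is disconnected or has at most two loops, so that $\sigma_{H_0}\in\cS$ is available. It remains to treat irreducible networks with three loops. By \eqref{eq:count} these have $v\in\{2,3,4\}$ internal vertices and $v+5$ edges.

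Let $V$ be the five-dimensional cycle space of $H^Y$. The momenta $k_e$ of the edges of $H$, and the momenta $p_1,p_2,p_3$ entering at the terminals, are elements of $V^*$ with $p_1+p_2+p_3=0$. We have
\[
\psi_{H^Y}=\det\Big(Q+\sum_{e\in E_H}\alpha_ek_e^2\Big),\qquad Q=\sum_ix_ip_i^2 .
\]
If $L\subset\operatorname{Sym}^2V^*$ denotes the span of the $k_e^2$, then $\bar\rho_H=\sum_{M\in L}[\det(Q+M)\neq0]$.

\subsection{Networks that reduce to smaller ones}

Suppose that $H$ contains a triangle with two internal trivalent vertices. Let $k$ be the momentum between these vertices, and $l,l'$ the momenta on their edges outside the triangle. With suitable orientations, the other two sides carry $k+l$ and $k+l'$. The squares of these five momenta span the same space as $k^2,kl,kl',l^2,l'^2$.

Now rescale $k\mapsto sk$ and fix the hyperplane of $V^*$ that annihilates the triangle. This preserves $L$ and $Q$, and it multiplies the determinant by $s^2$. The scaling rule gives $\bar\rho_H=0$. From now on we exclude such triangles.

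If $v=2$, then $H$ is $K_{2,3}$ with an edge between its internal vertices. Here we use the variables $c_e=1/\alpha_e$. By the matrix-tree theorem, $\psi_{H^Y}\prod_ec_e$ is $x_1x_2x_3$ times the determinant of the quadratic form
\[
\sum_{e=\{w,w'\}\in E_H}c_e(\xi_w-\xi_{w'})^2+\sum_{i=1}^3\xi_i^2/x_i .
\]
Write the two internal coordinates as $\mu\pm\delta$. The seven squares in the first sum span the space with basis $(\mu-\xi_i)^2$, $\delta(\mu-\xi_i)$, $\delta^2$. So $\delta\mapsto s\delta$ induces a linear action on $c\in\C^7$ that multiplies the polynomial by $s^2$, for all $x$. The sum over $\C^7$ therefore vanishes. Its terms with some $c_e=0$ are zero or belong to networks with deleted edges. Hence $\rho_H\in\cS$ by induction.

Exactly four networks remain. We list the terminals adjacent to each internal vertex in braces.
\begin{itemize}
\item Let $v=3$. At least six of the eight edges end at terminals, and the internal degrees sum to at least nine. So one or two edges join internal vertices. If there is only one, all internal vertices are trivalent and its ends share a terminal, which we excluded. Thus the internal vertices form a path and all terminals have degree two. Along the path we find
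\[
H_1\colon\ \{1,2\},\{3\},\{1,2,3\}
\qquad\text{or}\qquad
H_2\colon\ \{1,3\},\{1,2\},\{2,3\}.
\]
\item Let $v=4$. Equality holds in \eqref{eq:count}, so internal vertices are trivalent and terminals have degree two. The three internal edges form a star or a path, and adjacent internal vertices share no terminal. The star has leaves $\{2,3\},\{1,3\},\{1,2\}$, and $H^Y$ is the cube. The path reads $\{1,2\},\{3\},\{2\},\{1,3\}$, and $H^Y$ is the Wagner graph, the M\"obius ladder with four rungs.
\end{itemize}

\subsection{Passage to Gram determinants}

A quadratic form $P$ on $V^*$ assigns scalar products $\pr{k}{l}=P(k+l)-P(k)-P(l)$ to the momenta. We write $\det P$ for the determinant of these products in a basis, and $u_i=P(p_i)$. The annihilator $L^\perp$ consists of the forms with $P(k_e)=0$ for all $e\in E_H$. The pairing of $P$ with $Q$ is $x\cdot u$.

\begin{lemma}\label{lem:dual}
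$\bar\rho_H$ is an integer multiple of
\begin{equation}\label{eq:tau}
\tau_H(x)=\sum_{P\in\PP(L^\perp)}[\det P\neq0]\,[x\cdot u\neq0].
\end{equation}
\end{lemma}
\begin{proof}
The identity $\sum_j(-1)^j\binom rj=[r=0]$ gives
\[
[\det(Q+M)\neq0]=\sum_{j=0}^5(-1)^j\sum_{K\in\mathrm{Gr}(j,V)}[K\subset\ker(Q+M)].
\]
For fixed $K$, the solutions $M\in L$ form an affine space or the empty set. They exist if and only if $Q\in L+\operatorname{Sym}^2K^\perp$. Equivalently, $x\cdot u$ vanishes on $W_K=\{P\in L^\perp\colon P|_{K^\perp}=0\}$. So the sum over $M$ equals $1-\sum_{P\in\PP(W_K)}[x\cdot u\neq0]$.

The term $1$ cancels in the sum over $j$ and $K$. With $U=K^\perp$ we obtain
\[
\bar\rho_H=\sum_{P\in\PP(L^\perp)}[x\cdot u\neq0]\ \iota(P),
\qquad
\iota(P)=\sum_{U\subseteq V^*}(-1)^{\dim U}\,[P|_U=0].
\]
Suppose that $P$ has a radical $N$ of dimension $r>0$. An isotropic $U$ is given by $U\cap N$, by its isotropic image in $V^*/N$, and by a point of an affine space. The choice of $U\cap N$ contributes the factor $\sum_i(-1)^i\binom ri=0$, so $\iota$ vanishes on degenerate forms.

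The non-degenerate forms modulo scalars are a single orbit of $\mathrm{PGL}_5$. Its stabilizer $\mathrm{SO}_5$ is connected, so equivariant local systems on this orbit are trivial. Hence $\iota$ is an integer there.
\end{proof}

It remains to check $\tau_H\in\cS$ in four cases. Every sum below is an instance of \eqref{eq:rules}.

\subsection{The networks $H_1$ and $H_2$}

For $H_1$, let $a$ and $k-a$ flow from the terminals $1$ and $2$ into the first vertex, and $l$ from terminal $3$ into the second. The other edges carry $k$, $k+l$, $p_1-a$, $p_2-k+a$ and $p_3-l$. So on $L^\perp$ the momenta $k,a,l$ are null, and
\[
\pr ka=\pr kl=0,\qquad\pr a{p_1}=u_1,\qquad\pr{k-a}{p_2}=u_2,\qquad\pr l{p_3}=u_3 .
\]
The free coordinates are $u$, $n=\pr al$, $\mu=\pr l{p_1}$ and $\kappa_i=\pr k{p_i}$ for $i=1,2$. Put $p=\kappa_2p_1-\kappa_1p_2$. In the basis $k,a,l,p_1,p_2$, expansion along the row and column of $k$ gives
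\[
\det P=2n\big(nP(p)-\pr ap\pr lp\big).
\]
The sum over $n$ is $-[P(p)\pr ap\pr lp\neq0]$. Only $\pr lp=(\kappa_1+\kappa_2)\mu+\kappa_1u_3$ depends on $\mu$. So the sum over $\mu$ imposes $\kappa_2=-\kappa_1\neq0$ and $u_3\neq0$. Then $P(p)=\kappa_1^2u_3$ and $\pr ap=\kappa_1(\kappa_1-u_1+u_2)$, and the sum over $\kappa_1$ leaves $[u_3\neq0][u_1\neq u_2]$. With $u_3=1$ and $u_1=u_2+s$,
\begin{equation}\label{eq:H1}
\tau_{H_1}=\sum_{s\in\C^*}\sum_{u_2\in\C}[(x_1+x_2)u_2+x_1s+x_3\neq0]=-[x_1+x_2=0][x_1x_3\neq0].
\end{equation}

For $H_2$, let $a,b$ flow from the terminals $1,3$ into the first vertex, and $a',b'$ from the last vertex to the terminals $2,3$. The other edges carry $a+b$, $a'+b'$, $p_1-a$ and $p_2+a'$. We have $p_3=b-b'$, and we put $p=p_1+b=b'-p_2$ and $r=P(p)$. On $L^\perp$ the planes spanned by $a,b$ and by $a',b'$ are isotropic. Their products with $p$ and with each other are
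\[
A=\begin{pmatrix}u_1\\r-u_1\end{pmatrix},\qquad
B=\begin{pmatrix}u_2\\r-u_2\end{pmatrix},\qquad
\begin{pmatrix}\pr a{a'}&\pr a{b'}\\\pr b{a'}&\pr b{b'}\end{pmatrix}
=\begin{pmatrix}n_1&n_2\\n_3&n_4\end{pmatrix},
\]
where $n_4=-u_3$. The free coordinates are $u,r,n_1,n_2,n_3$. With $\delta=n_1n_4-n_2n_3$, a Schur complement gives
\[
\det P=2\delta Z,\qquad Z=r\delta-A_1B_1n_4+A_2B_1n_2+A_1B_2n_3-A_2B_2n_1 .
\]
If $n_4=0$, then $\delta=-n_2n_3\neq0$ and the sum over $n_1$ imposes $A_2B_2=0$. Then $Z$ is proportional to $n_2$ or to $n_3$, and the sum over that variable vanishes. If $n_4\neq0$, we replace $n_1$ by $\delta\in\C^*$ and use
\[
n_4Z=\delta\,(rn_4-A_2B_2)-(A_1n_4-A_2n_2)(B_1n_4-B_2n_3).
\]
The sums over $\delta,n_2,n_3$ give $-[A_2=B_2=0][rA_1B_1\neq0]$. After summing over $r$ we are left with $-[u_1=u_2\neq0][u_3\neq0]$, so
\begin{equation}\label{eq:H2}
\tau_{H_2}=-\sum_{s\in\C^*}[x_1+x_2+sx_3\neq0]=[x_1+x_2\neq0][x_3\neq0].
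\end{equation}

\subsection{The cube}

Read indices modulo three. Let $k_i$, with $k_1+k_2+k_3=0$, flow from the centre to the leaf that is not adjacent to terminal $i$. From there $l_i$ flows to terminal $i+1$, and $k_i-l_i$ to terminal $i-1$. On $L^\perp$ we have $\pr{k_i}{k_j}=\pr{k_i}{l_i}=P(l_i)=0$. The free coordinates are
\[
m_i=\pr{l_i}{k_{i-1}}=-\pr{l_i}{k_{i+1}}
\qquad\text{and}\qquad
n_i=-\pr{l_{i+1}}{l_{i-1}}.
\]
From $-p_i=l_{i-1}+k_{i+1}-l_{i+1}$ we get $u_i=m_{i-1}+n_i$. The products of $k_1,k_2$ with $l_1,l_2,l_3$ form a matrix with signed maximal minors $m_2m_3$, $m_1m_3$, $m_1m_2$. Therefore
\[
\det P=2P(m_2m_3l_1+m_1m_3l_2+m_1m_2l_3)=-2m_1m_2m_3\,(m\cdot n).
\]
Fix $m\in\PP^2$ and sum over $n\in\C^3$. If $m$ and $x$ are not proportional, then $m\cdot n$ and $x\cdot u$ are independent affine coordinates, and the sum vanishes. Otherwise we take $m=x$ and find $x\cdot u=m\cdot n+q(x)$. Hence
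\begin{equation}\label{eq:cube}
\tau_H=-[x_1x_2x_3\,q(x)\neq0].
\end{equation}

\subsection{The Wagner graph}

Terminal $1$ and the internal path form a pentagon. Let $k_1,\ldots,k_5$ be its momenta, starting and ending at terminal $1$. The other four edges carry $k_{i+1}-k_i$. So $L^\perp$ is defined by $n_{ij}:=\pr{k_i}{k_j}=0$ for $|i-j|\leq1$. From $p_1=k_1-k_5$, $p_2=k_2-k_1+k_4-k_3$ and $p_3=k_3-k_2+k_5-k_4$ we get
\begin{gather*}
u_1=-n_{15},\qquad u_2=n_{13}-n_{14}+n_{24},\qquad u_3=n_{35}-n_{25}+n_{24},\\
\det P=2n_{13}n_{24}n_{35}\,(n_{14}n_{25}-n_{15}n_{24}).
\end{gather*}
Normalize $n_{24}=1$ and write $n_{15}=n_{14}n_{25}-s$. The sums over $n_{13},n_{35},s\in\C^*$ give
\[
-[x_1x_2x_3\neq0]\,\big[x_2+x_3-x_3n_{25}-(x_1n_{25}+x_2)\,n_{14}\neq0\big].
\]
The sum over $n_{14}\in\C$ imposes $n_{25}=-x_2/x_1$, and then $x_2+x_3-x_3n_{25}=q(x)/x_1$. We obtain \eqref{eq:cube} once more.

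The lines and the conic that occur together in \eqref{eq:H1}, \eqref{eq:H2} or \eqref{eq:cube} intersect only in the points $\uv_i$ and $\uv_1-\uv_2$. So all three classes lie in $\cS$. This completes the proof of proposition~\ref{prop:three} and of theorem~\ref{thm:main}.

\section{Graphs with more loops}\label{sec:more}

We now prove theorem~\ref{thm:family}. Deleting or contracting an edge does not increase the size of any boundary in definition~\ref{def:F}. Nor does it increase the loop number of the core with its boundary identified. So $\cF$ is minor-closed. By corollary~\ref{cor:induction} and the previous sections, it suffices to find an admissible pair in each simple $3$-connected $G\in\cF$ with at least six loops.

If $N-m\leq2$, the edges outside the core form a path, possibly empty. Identifying the boundary of the core amounts to contracting this path, so $G$ would have at most five loops. Hence $m\leq N-3$. We may also assume $m\geq2$.

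By $3$-connectivity, $H^{(i)}=\{e_1,\ldots,e_i\}$ has exactly three boundary vertices for $m\leq i\leq N-3$. We take them as terminals. Each step from $H^{(i)}$ to $H^{(i+1)}$ then attaches a leg or joins two terminals, and the last three edges form a star or a triangle. The core $H^{(m)}$ is disconnected or has at most three loops, so $\rho_{H^{(m)}}\in\cS$.

We do not control $\sigma_{H^{(m)}}$ on the conic, and we use $\vartheta$ to remove that locus. Start from the parameters $x$ or $y$ of the last three edges and absorb $e_{N-3},\ldots,e_{m+1}$ in turn. A leg replaces $x$ by $x+\alpha_e\uv_k$, and an edge between terminals replaces $y$ by $y+\uv_k/\alpha_e$. In between we convert with $y=x/q(x)$ or $x=y/q(y)$.

No step involves a subtraction. So at each stage the value of $q$ is a polynomial with non-negative coefficients, divided by a product of variables and of earlier such numerators. Let $\vartheta$ be the product of all these numerators. Then $\vartheta\neq0$ says precisely that $q\neq0$ at every stage. On this set, $\psi_G$ vanishes if and only if the polynomial \eqref{eq:YD} of the core vanishes at the resulting point.

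Summing over $\alpha_{e_1},\alpha_{e_2},\ldots$ in this order now produces the classes
\[
\rho^{(m)}=[q\neq0]\,\rho_{H^{(m)}},\qquad\rho^{(i+1)}=[q\neq0]\,T_{k_i}\rho^{(i)},
\]
where $k_i$ is the coordinate shifted by $e_{i+1}$. The formula is the same for both kinds of edges, because $x$ and $y$ define the same point of $\PP^2$. By lemma~\ref{lem:S}, all $\rho^{(i)}$ lie in $\cS$. Finally \eqref{eq:last}, with $1/t$ in place of $t$ for a triangle, shows that two of the last three edges form an admissible pair.

If a six-loop graph contains a triangle, we order the edges of the triangle last and take $m=N-3$. Contracting the triangle leaves five loops, so the graph lies in $\cF$. This completes the proof of theorem~\ref{thm:family}.

\begin{example}
Replace a vertex of the Wagner graph by a triangle, then one of the three new vertices by a triangle, and so on. This gives non-planar, $3$-connected cubic graphs in $\cF$ with any number $h_G\geq5$ of loops. All their cuts expand into MZV.
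\end{example}

\section{Comments}\label{sec:comments}

\subsection{Tensor integrals}\label{sec:tensor}

An integral with scalar products of momenta in the numerator is a linear combination, over $\Q[D,a]$, of scalar integrals of the same graph with integer shifts of the $a_e$ and even shifts of $D$ \cite{Tarasov}. Functions of zeta type are stable under these operations. So theorems~\ref{thm:main} and~\ref{thm:family} hold with arbitrary such numerators.

\subsection{Comparison with other methods}

\paragraph{Differential equations}
Henn, Smirnov and Smirnov \cite{HSS} computed single-scale integrals by introducing an auxiliary scale and matching asymptotic expansions. Section~\ref{sec:criterion} follows this idea. However, it obtains the required properties of the differential equation without constructing it, for all indices at once.

\paragraph{Euler characteristics}
Euler characteristics count master integrals \cite{LP,BBKP}, and their drops locate the singularities of integrals with generic exponents \cite{Esterov,FMT,MH}. Step 3 of proposition~\ref{prop:hyperlog} is a direct proof of the case we need. Our additions are step 4, which deduces unipotence of the $\varepsilon$-expansion from the untwisted fibres, and the control of the constants by minors.

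\paragraph{Point counts}
The rules \eqref{eq:rules} are the linear eliminations used to count points on graph hypersurfaces \cite{Stembridge,BS}. Lemma~\ref{lem:dual} is an analogue of the maximal cut in Baikov's representation \cite{Baikov}.

\subsection{Limitations}

The argument does not bound the weight of the coefficients, and it does not replace hyperlogarithms as a tool to compute them. At five loops, the master integrals are known to be MZV up to weight nine \cite{GaC}. Theorem~\ref{thm:family} gives an all-order statement when the glued graph contains a triangle, but the general five-loop case remains open.

\end{document}
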